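# The charged Riemannian Penrose inequality in all dimensions, with dilaton fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Riemannian Penrose inequality with charge in every dimension $n\ge3$, with equality only for the Reissner–Nordström–Tangherlini slice. The horizon may be disconnected or singular, charged matter is allowed, and there is no spin or symmetry assumption. This is a special case of a sharp inequality for several Maxwell fields coupled to dilatons, which is new in dimension three as well. It proves the Einstein–Maxwell–dilaton Penrose inequality conjectured by Khuri, Weinstein and Yamada for source-free fields, including its rigidity statement. The proof combines Bi and Zhu's treatment of singular enclosures with a conformal flow that removes the charge.

## 1. Introduction

Let $(M^n,g)$ be asymptotically flat with ADM mass $m$, bounded by a horizon of area $A$. Let $\omega$ be the area of the unit $(n-1)$-sphere, and put
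$$a=(A/\omega)^{\frac{n-2}{n-1}}.$$
If $R_g\ge0$, the Riemannian Penrose inequality states that $a\le 2m$. It is due to Huisken–Ilmanen [11] and Bray [2] for $n=3$, and to Bray–Lee [3] for $n\le7$. Bi and Zhu [1] proved it for all $n$, using the positive mass theorem of Brendle–Wang [4].

Suppose there is also a divergence-free electric field $E$ of total charge $q$, with $R_g\ge(n-1)(n-2)|E|^2$. The expected inequality is then
$$a\le m+\sqrt{m^2-q^2}.\tag{1.1}$$
For $a\ge|q|$ this is equivalent to $m\ge\frac12(a+q^2/a)$. The latter form can fail when $a<|q|$ [21].

### Previous results

* For $n=3$ and a connected horizon, (1.1) follows from Jang [12] and Huisken–Ilmanen [11], with rigidity by Disconzi–Khuri [7]. Khuri, Weinstein and Yamada [13] treated disconnected horizons. Charged matter is discussed in [14, 18].
* For $n\ge4$, the inequality was conjectured by de Lima, Girão, Lozório and Silva [6], who proved it for a class of hypersurfaces of $\mathbb R^{n+1}$. It is also known in spherical symmetry [15]. To our knowledge it was open in every dimension $n\ge4$.
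* With a dilaton field and $n=3$, Khuri, Weinstein and Yamada conjectured that $m\ge\frac12\sqrt{a^2+2q^2}$ [14, Conjecture 1.7]. We know of no earlier proof, even for a connected horizon.

Recent work on charged data without time symmetry assumes a 2-convexity condition [22] or has a suboptimal constant [23]. We consider only the Riemannian problem.

### Setting

An *exterior region* is a subset $M$ of a smooth Riemannian manifold $(\overline M{}^n,g)$, $n\ge3$, with the following properties. It is the closure of its connected interior $\Omega$. Its boundary $\Sigma$ is compact and nonempty. Outside a compact set it is diffeomorphic to the complement of a ball in $\mathbb R^n$, and
$$g-\delta=O_2(r^{-\tau})\ \text{ for some }\tau>\tfrac{n-2}2,\qquad R_g\in L^1(M).$$
We decrease $\tau$ so that $\tau<n-2$. A manifold with smooth boundary is regarded as a subset of any smooth extension.

Let $\mathcal F(M)$ be the class of finite perimeter sets $F\subset M$ with $M\setminus F$ bounded, modulo null sets. The perimeter $P(F)$ is taken in $\overline M$, so it counts boundary lying on $\Sigma$. From now on,
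$$A=A(M,g)=\inf_{F\in\mathcal F(M)}P(F),\qquad a=(A/\omega)^{\frac{n-2}{n-1}}.$$
Mean curvature is $H=\operatorname{div}_\Sigma\nu$, where $\nu$ points into $M$. We allow two kinds of boundary.

* $\Sigma$ is *trapped* if it is smooth and $H\le0$. It is *strictly trapped* if $H<0$.
* $\Sigma$ is a *horizon* if it is an almost-minimizing boundary [1, Definition 2.1], its regular part is minimal, and $M$ is the unique minimizer of $P$ in $\mathcal F(M)$. In this case $A=|\Sigma|$.

Horizons are the boundaries considered in [1], and they include the usual outermost minimal hypersurfaces. They may be singular if $n\ge8$.

Fix weights $s_1,\dots,s_N>0$ with $\sum s_j=1$. A *data set* is an exterior region together with smooth functions $f_j=O_2(r^{-\tau})$ and smooth one-forms $Y_j=O_1(r^{-\tau-1})$ on $\overline M$, such that $\sum s_jf_j=0$. Put
$$S_g=\frac{n-2}{4(n-1)}R_g,\qquad \rho_j=e^{-2f_j}\operatorname{div}(e^{2f_j}Y_j).$$
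The data set is *admissible* if
$$S_g\ge\sum_j s_j\big(|df_j|^2+|Y_j|^2+|\rho_j|\big)\quad\text{on }M.\tag{1.2}$$
The $f_j$ are the dilatons, the $Y_j$ the Maxwell fields, and the $\rho_j$ the charge densities. The last term in (1.2) is the local mass–charge bound of Gibbons–Hull [8]. It vanishes for source-free fields. The total charges are
$$q_j=\frac{2}{(n-2)\omega}\lim_{L\to\infty}\int_{\{r=L\}}Y_j(\nu).$$
They exist because (1.2) makes $\operatorname{div}Y_j$ integrable.

**The model.** Given $\mu>0$ and $q_1,\dots,q_N\in\mathbb R$, define on $\{r^{n-2}\ge2\mu\}$
$$t=\sqrt{1-\frac{2\mu}{r^{n-2}}},\qquad Z_j=1+\frac{\sqrt{\mu^2+q_j^2}-\mu}{r^{n-2}},\qquad Z=\prod_jZ_j^{s_j},$$
$$g=Z^{\frac2{n-2}}\Big(\frac{dr^2}{t^2}+r^2g_{S^{n-1}}\Big),\qquad e^{2f_j}=\frac{Z_j}{Z},\qquad Y_j=d\operatorname{artanh}\frac{q_j\,t}{\mu+\sqrt{\mu^2+q_j^2}}.\tag{1.3}$$
These are the static slices of the standard non-extremal charged black holes [5, 9].

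### Results

**Theorem 1.** *Consider an admissible data set whose boundary is trapped or is a horizon.*

*(i) For every $\lambda\in[-1,1]^N$,*
$$m\ge\sum_js_j\lambda_jq_j+\frac a2\prod_j(1-\lambda_j^2)^{s_j}.\tag{1.4}$$

*(ii) We have $m>\sum s_j|q_j|$. If $\mu>0$ is the unique solution of $m=\sum s_j\sqrt{\mu^2+q_j^2}$, then*
$$a\le\prod_j\Big(\mu+\sqrt{\mu^2+q_j^2}\Big)^{s_j}.\tag{1.5}$$

*(iii) If the boundary is a horizon, equality holds in (1.5) if and only if the data set is isomorphic to (1.3).*

Once $\mu>0$ exists, (1.5) is the case
$$\lambda_j=\frac{q_j}{\mu+\sqrt{\mu^2+q_j^2}}\tag{1.6}$$
of (1.4). Indeed, for this choice $\lambda_jq_j=\sqrt{\mu^2+q_j^2}-\mu$ and $1-\lambda_j^2=2\mu\big/\big(\mu+\sqrt{\mu^2+q_j^2}\big)$.

**Corollary 2 (Einstein–Maxwell).** *Let $M^n$, $n\ge3$, be an exterior region bounded by a horizon. Let $E=O_1(r^{-\tau-1})$ satisfy*
$$R_g\ge(n-1)(n-2)|E|^2+2(n-1)|\operatorname{div}E|,$$
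*and put $q=\omega^{-1}\lim_{L\to\infty}\int_{\{r=L\}}E(\nu)$. Then $m>|q|$ and (1.1) holds. Equality holds exactly for the Reissner–Nordström–Tangherlini exterior.*

*Proof.* Take $N=1$, $f_1=0$ and $Y_1=\frac{n-2}2E$. Then $\mu=\sqrt{m^2-q^2}$, and (1.3) is the Reissner–Nordström–Tangherlini slice with area radius $(r^{n-2}+m-\mu)^{1/(n-2)}$. ∎

**Corollary 3 (the Khuri–Weinstein–Yamada conjecture).** *Let $M^3$ be an exterior region bounded by a horizon of area $4\pi a^2$. Let $\varphi=O_2(r^{-\tau})$ and $E,B=O_1(r^{-\tau-1})$ satisfy*
$$R_g\ge2|d\varphi|^2+2e^{-2\varphi}(|E|^2+|B|^2),\qquad \operatorname{div}(e^{-2\varphi}E)=\operatorname{div}B=0.$$
*If $q_E,q_B$ are the total charges, then*
$$m\ge\tfrac12\sqrt{a^2+2q_E^2+2q_B^2}.$$
*Equality holds exactly for the static slice of the purely electric or purely magnetic Gibbons black hole.*

*Proof.* Take $N=2$, $s_1=s_2=\frac12$, $f_2=-f_1=\varphi/2$, $Y_1=e^{-\varphi}E/\sqrt2$ and $Y_2=e^{-\varphi}B/\sqrt2$. Then $\rho_j=0$, condition (1.2) holds, and $(q_1,q_2)=\sqrt2(q_E,q_B)$. Put $e_j=\sqrt{\mu^2+q_j^2}$, so that $2m=e_1+e_2$. By (1.5),
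$$4m^2-q_1^2-q_2^2-a^2\ge2\mu^2+2e_1e_2-(\mu+e_1)(\mu+e_2)=(e_1-\mu)(e_2-\mu)\ge0.$$
Equality means that the data set is (1.3) with $q_Eq_B=0$. If $q_B=0$, the substitution $\varrho=r+q_E^2/m$ turns (1.3) into Gibbons's solution
$$g=\frac{d\varrho^2}{1-2m/\varrho}+\varrho\Big(\varrho-\frac{q_E^2}m\Big)g_{S^2},\qquad e^{2\varphi}=1-\frac{q_E^2}{m\varrho}.$$
The case $q_E=0$ is its magnetic dual. ∎

**Other couplings.** Theorem 1 covers every dilaton coupling $\alpha\neq0$ in every dimension. Suppose that
$$R_g\ge\tfrac{n-1}{n-2}|d\varphi|^2+(n-1)(n-2)e^{-2\alpha\varphi}|E|^2,\qquad \operatorname{div}(e^{-2\alpha\varphi}E)=0.$$
Then take $(s_1,s_2)=(1,\alpha^2)/(1+\alpha^2)$, $f_1=-\alpha\varphi/2$, $f_2=\varphi/(2\alpha)$, $Y_1=\frac{n-2}2\sqrt{1+\alpha^2}\,e^{-\alpha\varphi}E$ and $Y_2=0$.

**The charge density term is needed.** The conjecture in [14] also permits compactly supported charge densities without a corresponding term in the energy condition. In that form it is false, by an example of the kind used in [14, 18].

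Take $\varphi=0$ and $B=0$. Let $Q(r)$ increase from $0$ to $q>0$ on $[L,L+1]$ and be constant elsewhere. On $\{r\ge a\}$ put
$$g=\frac{dr^2}{1-2\mathsf m(r)/r}+r^2g_{S^2},\qquad \mathsf m(r)=\frac a2+\int_a^r\frac{Q(\varrho)^2}{2\varrho^2}\,d\varrho,\qquad E=\frac{Q}{r^2}\,\nu .$$
Then $R_g=2|E|^2$ and the charge is $q$, but $m\to a/2$ as $L\to\infty$. With the terms $|\rho_j|$ of (1.2) included, Corollary 3 holds for arbitrary sources by the same proof.

### Method

Bi and Zhu handle a singular minimizing enclosure by first giving its mean curvature a strict sign and then applying Gromov's one-sided smoothing. We use this at every step of a discrete conformal flow modelled on Bray's, so that all our boundary value problems are posed on smooth domains.

The flow differs from that of [13], which preserves the charge. Condition (1.2) is a convex combination of conformally covariant inequalities for the $2N$ one-forms $df_j\pm Y_j$. We deform each form by its own conformal factor, and the metric by the geometric mean of these factors. Such geometric means also appear in Simon's conformal positive mass theorem and in black hole uniqueness proofs [19, 17].

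This deformation creates charged matter but preserves (1.2) exactly. It moves the parameter $\lambda$ in (1.4) toward $0$, where (1.4) is the uncharged inequality. A coarea argument controls the area. We need neither a continuous-time limit nor convergence of the flow.

## 2. Preliminaries

Put $p=2(n-1)/(n-2)$, so that $a=(A/\omega)^{2/p}$.

### Fluxes and conformal changes

For a one-form $W=O(r^{-\tau-1})$, define
$$\operatorname{Fl}(W)=\frac1{(n-2)\omega}\lim_{L\to\infty}\int_{\{r=L\}}W(\nu)$$
when the limit exists, for example when $\operatorname{div}W$ is integrable near infinity. Thus $q_j=2\operatorname{Fl}(Y_j)$. Since $2\tau>n-2$, terms of order $r^{-2\tau-2}$ are integrable. For the same reason, multiplying $W$ or $g$ by $1+O(r^{-\tau})$ does not change the flux.

Let $u=1+O_2(r^{-\tau})$ be positive with $\Delta u\in L^1$, and let $g'=u^{4/(n-2)}g$. Area elements are multiplied by $u^p$, and
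$$m'=m-2\operatorname{Fl}(d\log u),\qquad H'=u^{-\frac2{n-2}}(H+p\,\partial_\nu\log u),\qquad \operatorname{div}_{g'}W=u^{-\frac4{n-2}-2}\operatorname{div}(u^2W).\tag{2.1}$$

Define
$$S_g[W]=S_g-\operatorname{div}W-|W|^2.$$
Up to normalization, this is the scalar curvature of a Weyl connection. The formula $S_{g'}=u^{-4/(n-2)}(S_g-\Delta u/u)$ and direct expansion give, for positive $u$ and $v$,
$$S_{g'}[W-d\log u]=u^{-\frac4{n-2}}S_g[W],\tag{2.2}$$
$$S_g[W+d\log v]=S_g[W]-v^{-1}\big(\Delta v+2\langle W,dv\rangle\big).\tag{2.3}$$

### Linear equations

Suppose $\Sigma$ is smooth. Let $b=O_1(r^{-\tau-1})$ be a smooth one-form, and let $V=O(r^{-\tau-2})$ be nonnegative and locally Lipschitz. The equation
$$\Delta\phi+2\langle b,d\phi\rangle=V\phi$$
has a *Neumann solution* $\phi$ with $\partial_\nu\phi=0$ on $\Sigma$, and a *Dirichlet solution* $\chi$ with $\chi=0$ on $\Sigma$. Both are $C^2$ up to $\Sigma$ and equal $1+O_1(r^{-\tau})$. If $V$ is smooth and compactly supported, both are smooth and equal $1+O_2(r^{-\tau})$.

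These standard facts follow by solving on large bounded domains, using the barrier $r^{-\tau}$, and applying scaled elliptic estimates. The maximum principle and Hopf's lemma give
$$0\le\chi<\phi\le1\ \text{ on }M,\qquad \chi>0\ \text{ in }\Omega,\qquad \partial_\nu\chi>0\ \text{ on }\Sigma.$$
In particular, $|d\log\chi|=O(1/\operatorname{dist}(\cdot,\Sigma))$ near $\Sigma$.

### Quoted results

Let $(M,g)$ be an exterior region with $R_g\ge0$.

**(R1) Penrose inequality** [1, Theorem 1.2]. If $\Sigma$ is a horizon, then $m\ge a/2$, with equality only for a Schwarzschild exterior. It suffices that $g$ be smooth in $\Omega$ and up to the regular part of $\Sigma$, with a $C^{2,\alpha}$ extension across $\Sigma$.

**(R2) Mass–capacity inequality** [2], [1, Lemma 3.10]. Suppose $\Sigma$ is trapped. If $t$ is harmonic, vanishes on $\Sigma$ and tends to $1$, then $m\ge\operatorname{Fl}(dt)$.

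**(R3) Smoothing** [10], [1, Lemma 3.8 and Proposition A.2]. Let $F\in\mathcal F(M)$ have almost-minimizing boundary contained in $\Omega$. Suppose its regular part is smooth with $H\le-\gamma<0$, for the normal pointing into $F$. Then there are smooth domains $F_i\subset F$ in $\mathcal F(M)$ with $H<0$ on $\partial F_i$ and $P(F_i)\to P(F)$.

**(R4) Approximation of horizons** [1, Lemmas 3.7 and 3.8, as combined at the start of the proof of Lemma B.2]. Suppose $\Sigma$ is a horizon. Let $v$ be harmonic, equal to $1$ on $\Sigma$ and tending to $0$. Put $g_\varepsilon=(1+\varepsilon v)^{4/(n-2)}g$. For small $\varepsilon>0$ there are exterior regions $M_\varepsilon\subset\Omega$ whose boundaries are strictly trapped for $g_\varepsilon$, with $\limsup_{\varepsilon\to0}P_{g_\varepsilon}(M_\varepsilon)\le A$.

For $n\le7$ the boundaries in (R3) and (R4) are smooth, and both statements are elementary. In these dimensions our inequalities therefore rest only on [2, 3].

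### Enclosures

We use standard compactness and regularity theory for sets of finite perimeter [16]. The isoperimetric inequality for bounded subsets of an asymptotically flat manifold gives
$$\operatorname{Vol}(M\setminus F)\le C(M,g)\big(P(F)+|\Sigma|\big)^{\frac n{n-1}}\qquad(F\in\mathcal F(M)).\tag{2.4}$$

Choose $r_0$ so large that the spheres $\{r=L\}$, $L\ge r_0$, have positive mean curvature. Apply the divergence theorem to their unit normal field on $\{r>r_0\}\setminus F$. This gives
$$P(F\cup\{r>r_0\})\le P(F),\tag{2.5}$$
with strict inequality unless $F\supset\{r>r_0\}$.

**Lemma 4.** *Suppose $R_g\ge0$ and $\Sigma$ is strictly trapped.*

*(a) We have $m\ge a/2$.*

*(b) For every $\eta>0$ there is an exterior region $F\subset\Omega$ with strictly trapped boundary and $P(F)\le A+\eta$.*

*Proof.* Let $d=\operatorname{dist}(\cdot,\Sigma)$. Choose $d_0,\gamma_0>0$ so that $d$ is smooth and $\Delta d<-\gamma_0$ on the collar $\{d\le d_0\}$. For $0\le\gamma\le\gamma_0$ consider
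$$J_\gamma(F)=P(F)+\gamma\operatorname{Vol}(M\setminus F).$$
The divergence theorem for $\nabla d$ on $G=F\cap\{d<d_0\}$ gives
$$P(F\setminus G)-P(F)\le\int_G\Delta d.$$
So removing $G$ strictly decreases $J_\gamma$ unless $G$ is null. Together with (2.5) and compactness, this shows that $J_\gamma$ has a minimizer in $\mathcal F(M)$, and that every minimizer avoids the collar and contains $\{r>r_0\}$. The boundary of a minimizer is therefore almost-minimizing, and its regular part is smooth with $H=-\gamma$.

For (a), take $\gamma=0$ and choose a minimizer that maximizes $\operatorname{Vol}(M\setminus F)$. It has no bounded component, since deleting one would lower the perimeter. Its boundary is a horizon of area $A$, so (R1) applies.

For (b), take $\gamma>0$ small. By (2.5), a minimizer satisfies $P(F)\le A+\gamma\operatorname{Vol}(M\setminus\{r>r_0\})$. Apply (R3) and keep the unbounded component. ∎

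**Lemma 5.** *Suppose $\Sigma$ is a horizon, $F_i\in\mathcal F(M)$ and $P(F_i)\to A$. Then $\operatorname{Vol}(M\setminus F_i)\to0$, and the perimeter of $F_i$ outside any neighborhood of $\Sigma$ tends to $0$.*

*Proof.* For every large $r_0$, the sets $F_i\cup\{r>r_0\}$ form a minimizing sequence by (2.5). By compactness and uniqueness of the minimizer, they converge to $M$. Hence $F_i\to M$ in $L^1_{\rm loc}$.

For any open neighborhood $U$ of $\Sigma$, lower semicontinuity gives $\liminf P(F_i;U)\ge A$. This proves the second assertion. The Euclidean Sobolev inequality, applied to a cutoff of the indicator function of $M\setminus F_i$, then gives
$$\operatorname{Vol}(\{r>2r_0\}\setminus F_i)^{\frac{n-1}n}\le C\,P(F_i;\{r>r_0\})+C\operatorname{Vol}(\{r_0<r<2r_0\}\setminus F_i)\to0.$$
This proves the first assertion. ∎

## 3. A mass–capacity inequality with charges

Throughout Sections 3–5, data sets are admissible and have trapped boundary. Write
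$$D(\lambda)=m-\sum_js_j\lambda_jq_j,\qquad \Pi(\lambda)=\prod_j(1-\lambda_j^2)^{s_j}.$$
Then (1.4) reads $D\ge\frac12a\Pi$. For a function $f$, put
$$\operatorname{div}_fW=e^{-2f}\operatorname{div}(e^{2f}W),\qquad d\vartheta_f=\frac{e^{2f}}{(n-2)\omega}\,d\mathrm{vol}_g.$$

Let $V_j=|Y_j|^2+|\rho_j|$. Let $\phi_j$ and $\chi_j$ be the Neumann and Dirichlet solutions of
$$\operatorname{div}_{f_j}d\phi=V_j\phi.\tag{3.1}$$
Integration by parts gives
$$x_j:=\operatorname{Fl}(d\phi_j)=\int_M(|d\phi_j|^2+V_j\phi_j^2)\,d\vartheta_{f_j},\qquad y_j:=\operatorname{Fl}(d\chi_j)=\int_M(|d\chi_j|^2+V_j\chi_j^2)\,d\vartheta_{f_j}.$$

Let $\psi_j^\pm$ be the Dirichlet solutions of
$$\Delta\psi_j^\pm+2\langle df_j\pm Y_j,\,d\psi_j^\pm\rangle=0,\tag{3.2}$$
and put $c_j^\pm=\operatorname{Fl}(d\psi_j^\pm)$.

**Lemma 6.** *Let $f$ be $0$ or one of the $f_j$, and let $V\in L^1(M)$. Let $W=O(r^{-\tau-1})$ be a $C^1$ one-form on $\Omega$ that has a flux and satisfies $\operatorname{div}_fW+|W|^2\le V$. Let $\zeta=1+O_1(r^{-\tau})$ be $C^1$ on $M$. Suppose $\zeta^2W$ extends continuously to $\Sigma$ with zero normal component. Then*
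$$\operatorname{Fl}(W)\le\int_M(|d\zeta|^2+V\zeta^2)\,d\vartheta_f.$$

*Proof.* Integrate the inequality
$$\operatorname{div}_f(\zeta^2W)\le V\zeta^2-\zeta^2|W|^2+2\zeta\langle d\zeta,W\rangle\le V\zeta^2+|d\zeta|^2.$$
There is no boundary term on $\Sigma$. ∎

**Proposition 7.** *The following hold.*

*(a) $0\le c_j^\pm\le y_j\mp q_j/2$.*

*(b) $m\ge\sum s_j(x_j+y_j)$.*

*(c) For $\lambda\in[-1,1]^N$, the numbers $I_j=x_j+\lambda_j^2y_j-\lambda_jq_j$ are nonnegative. With $I=\sum s_jI_j$,*
$$\sum_js_j(1-\lambda_j^2)y_j\le D(\lambda)-I.\tag{3.3}$$

*(d) $m>\sum s_j|q_j|$.*

*Proof.* (a) By (3.2), the form $W=\pm Y_j+d\log\psi_j^\pm$ satisfies
$$\operatorname{div}_{f_j}W+|W|^2=\pm\rho_j+|Y_j|^2\le V_j.$$
Since $\chi_j^2W\to0$ at $\Sigma$, Lemma 6 with $\zeta=\chi_j$ gives $\pm q_j/2+c_j^\pm\le y_j$. If $c_j^\pm$ were negative, the averages of $\psi_j^\pm$ over large coordinate spheres would strictly decrease to $1$. This contradicts $\psi_j^\pm\le1$.

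(b) Put $\Phi=\prod\phi_j^{s_j}$ and $W_j=df_j+d\log\phi_j$. By (3.1),
$$\operatorname{div}W_j+|W_j|^2=\Delta f_j+|df_j|^2+V_j.$$
Since $\sum s_jf_j=0$, we have $\sum s_jW_j=d\log\Phi$. Therefore
$$S_g[d\log\Phi]=\Big(S_g-\sum_js_j(|df_j|^2+V_j)\Big)+\sum_js_j\big|df_j+d\log\phi_j-d\log\Phi\big|^2.\tag{3.4}$$
Both terms on the right are nonnegative. This identity holds in $\Omega$ for any positive solutions of (3.1), in particular with the $\chi_j$ in place of the $\phi_j$.

Choose a smooth compactly supported $V_0$ with $0\le V_0\le S_g$. Let $\phi_0,\chi_0$ be the Neumann and Dirichlet solutions of $\Delta\phi=V_0\phi$. Their fluxes $x_0,y_0$ equal their energies, as above.

The metric $\phi_0^{4/(n-2)}g$ has nonnegative scalar curvature, trapped boundary and mass $m-2x_0$. The function $\chi_0/\phi_0$ is harmonic for this metric and has flux $y_0-x_0$. Hence (R2) gives $m\ge x_0+y_0$.

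Now apply Lemma 6 with $f=0$ and $V=S_g$ to the two pairs
$$(W,\zeta)=\Big(\sum s_j\,d\log\phi_j,\ \phi_0\Big),\qquad (W,\zeta)=\Big(\sum s_j\,d\log\chi_j,\ \chi_0\Big).$$
The differential inequality required there is (3.4). Since $0\le\chi_0\le\phi_0\le1$, adding the results gives
$$\sum_js_j(x_j+y_j)\le x_0+y_0+2\int_M(S_g-V_0)\,d\vartheta_0\le m+2\int_M(S_g-V_0)\,d\vartheta_0.$$
The last integral can be made arbitrarily small.

(c) We have $q_j/2=\int_M\operatorname{div}_{f_j}(\phi_j\chi_jY_j)\,d\vartheta_{f_j}$. Put $\xi_j=\lambda_j\chi_j$ and complete squares to obtain
$$I_j=\int_M\Big(|d\phi_j-\xi_jY_j|^2+|d\xi_j-\phi_jY_j|^2+|\rho_j|(\phi_j^2+\xi_j^2)-2\rho_j\phi_j\xi_j\Big)\,d\vartheta_{f_j}.\tag{3.5}$$
The last two terms together are at least $|\rho_j|(\phi_j-|\xi_j|)^2$, so $I_j\ge0$. Inequality (3.3) is a rearrangement of (b).

(d) Choose $\lambda_j=\pm1$ with $\lambda_jq_j=|q_j|$. Then (3.3) gives $m-\sum s_j|q_j|\ge I$. If $I_j=0$, then (3.5) shows that $\phi_j^2-\chi_j^2$ is constant. This is impossible, because it is positive on $\Sigma$ and tends to $0$ at infinity. ∎

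Part (b) is a version, for several weighted operators, of the Neumann–Dirichlet mass bound in [1, Proposition 3.12].

## 4. One step of the flow

Fix $\lambda\in(-1,1)^N$ and a step size $0<h\le1$. Put
$$\delta_j=h(1-\lambda_j^2),\qquad u_j^\pm=1+\delta_j(1-\psi_j^\pm),\qquad u=\prod_j(u_j^+u_j^-)^{s_j/2},\qquad\beta=\prod_j(1+\delta_j)^{s_j}.$$
Then $1\le u\le\beta\le1+h$, and $u=\beta$ on $\Sigma$. Define new data on $M$, and a new parameter, by
$$g'=u^{\frac4{n-2}}g,\qquad f_j'=f_j+\tfrac12\log(u_j^+u_j^-)-\log u,\qquad Y_j'=Y_j+\tfrac12\,d\log\frac{u_j^+}{u_j^-},\qquad \lambda_j'=\frac{\lambda_j}{1+\delta_j}.$$
Primed quantities refer to the new data and the new parameter. Also put
$$\Lambda=\sqrt m+\sum_j\|Y_j\|_{L^2(M,g)}.$$

**Proposition 8.** *Suppose $|f_j|\le\Theta$ on $M$ for all $j$. There is a constant $C$, depending only on $n$, the weights and $\Theta$, such that the following hold.*

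*(a) The new data set is admissible, and $\Sigma$ is strictly trapped for $g'$.*

*(b) $D'\le(1+2h)D-2hI$ and $\beta^2\Pi'\ge(1+2h)\Pi$.*

*(c) $|f_j'-f_j|\le h$, $\ \|d\log u\|_{L^2(M,g)}\le Ch\Lambda$, and $\Lambda'\le(1+Ch)\Lambda$.*

*(d) If $F\subset\Omega$ is an exterior region with smooth boundary and $P_{g'}(F)\le A'+h^2$, then*
$$\beta^pA\le A'+Ch^2+Ch\Lambda\operatorname{Vol}_g(M\setminus F)^{1/2}.$$

*Proof.* (a) We have $u_j^\pm=1+O_2(r^{-\tau})$ and $\Delta u_j^\pm=O(r^{-2\tau-2})$. So the decay conditions and the integrability of the scalar curvature persist. Also $\sum s_jf_j'=0$.

Put $W_j^\pm=df_j\pm Y_j$. For any signs $\sigma_1,\dots,\sigma_N$, the relation $\sum s_j\Delta f_j=0$ gives
$$\sum_js_jS_g[W_j^{\sigma_j}]=S_g-\sum_js_j\big(|df_j|^2+|Y_j|^2+\sigma_j\rho_j\big).$$
Thus (1.2) says exactly that the left side is nonnegative for every choice of signs. By construction,
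$$df_j'\pm Y_j'=W_j^\pm+d\log u_j^\pm-d\log u.$$
Since $u_j^\pm$ solves (3.2), formulas (2.2) and (2.3) yield
$$S_{g'}[df_j'\pm Y_j']=u^{-\frac4{n-2}}S_g[W_j^\pm].$$
So admissibility is preserved. Hopf's lemma gives $\partial_\nu u<0$ on $\Sigma$, and hence $H'<0$ by (2.1).

(b) Since $\operatorname{Fl}(d\log u_j^\pm)=-\delta_jc_j^\pm$, we have
$$m'=m+\sum_js_j\delta_j(c_j^++c_j^-),\qquad q_j'=q_j-\delta_j(c_j^+-c_j^-).\tag{4.1}$$
Use Proposition 7(a), then the relation $(1+\delta_j)\lambda_j'=\lambda_j$, and finally (3.3):
$$\begin{aligned}
D'&=m-\sum s_j\lambda_j'q_j+\sum s_j\delta_j\big[(1+\lambda_j')c_j^++(1-\lambda_j')c_j^-\big]\\
&\le m-\sum s_j\lambda_j'q_j+\sum s_j\delta_j(2y_j-\lambda_j'q_j)\\
&=D+2h\sum s_j(1-\lambda_j^2)y_j\\
&\le(1+2h)D-2hI.
\end{aligned}$$
The second inequality in (b) follows from
$$(1+\delta_j)^2\big(1-(\lambda_j')^2\big)=1-\lambda_j^2+2\delta_j+\delta_j^2\ge(1+2h)(1-\lambda_j^2).$$

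(c) Both $\frac12\log(u_j^+u_j^-)$ and $\log u$ take values in $[0,h]$, which gives the first bound.

Proposition 7(a),(b) gives $c_j^\pm\le2y_j\le2m/s_j$. With (4.1) it also gives $m'\le(1+2h)m$. Multiply (3.2) by $\psi=\psi_j^\pm$ and integrate. Since $0\le\psi\le1$,
$$c_j^\pm=\int_M\big(|d\psi|^2\mp2\psi\langle Y_j,d\psi\rangle\big)\,d\vartheta_{f_j}\ge\int_M\big(\tfrac12|d\psi|^2-2|Y_j|^2\big)\,d\vartheta_{f_j}.$$
Hence $\|d\psi_j^\pm\|_{L^2}\le C\Lambda$ and $\|d\log u_j^\pm\|_{L^2}\le Ch\Lambda$. This gives the second bound. The third follows from $m'\le(1+2h)m$ and
$$\|Y_j'\|_{L^2(g')}=\|uY_j'\|_{L^2(g)}\le(1+h)\big(\|Y_j\|_{L^2(g)}+Ch\Lambda\big).$$

(d) Put $\Gamma=\partial F$ and $\zeta=(\beta/u)^p-1$. Then $0\le\zeta\le2^p-1$, and $\zeta=0$ on $\Sigma$. For almost every $\ell>0$, the set $F\cup\{\zeta>\ell\}$ belongs to $\mathcal F(M)$, and its boundary is contained in
$$\big(\Gamma\cap\{\zeta\le\ell\}\big)\cup\big(\{\zeta=\ell\}\setminus F\big).$$
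Its $g'$-perimeter is at least $A'\ge|\Gamma|_{g'}-h^2$. Therefore
$$|\Gamma\cap\{\zeta>\ell\}|_{g'}\le h^2+|\{\zeta=\ell\}\setminus F|_{g'}.$$
Integrate over $0<\ell<2^p-1$ and use the coarea formula:
$$\int_\Gamma\zeta\,d\sigma_{g'}\le(2^p-1)h^2+\int_{M\setminus F}|d\zeta|_{g'}\,d\mathrm{vol}_{g'}=(2^p-1)h^2+p\beta^p\int_{M\setminus F}|d\log u|_g\,d\mathrm{vol}_g.$$
On the other hand,
$$\beta^pA\le\beta^p|\Gamma|_g=\int_\Gamma(1+\zeta)\,d\sigma_{g'}\le A'+h^2+\int_\Gamma\zeta\,d\sigma_{g'}.$$
The Cauchy–Schwarz inequality and (c) complete the proof. ∎

## 5. The inequality for trapped boundaries

By continuity it suffices to prove (1.4) for $\lambda\in(-1,1)^N$. Fix $T>0$ and an integer $K\ge T$, and put $h=T/K$.

**The iteration.** Start from the given data on $M_0=M$, with $\lambda^{(0)}=\lambda$. Given data on $M_k$ with metric $g_k$ and parameter $\lambda^{(k)}$, apply the step of Section 4. This produces new fields, a metric $g_{k+1}$ on $M_k$, a parameter $\lambda^{(k+1)}$ and a number $\beta_k$. By Lemma 4(b), choose an exterior region $M_{k+1}$ in the interior of $M_k$, with boundary strictly trapped for $g_{k+1}$, such that
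$$P_{g_{k+1}}(M_{k+1})\le A(M_k,g_{k+1})+h^2.\tag{5.1}$$
Restrict the new data to $M_{k+1}$. The restriction changes neither mass nor charges.

Write $A_k,a_k,m_k,D_k,\Pi_k,\Lambda_k$ for the quantities at stage $k\le K$, and put $B_k=\beta_0\cdots\beta_{k-1}\in[1,e^T]$. Below, $C$ may depend on the initial data and on $T$, but not on $K$ or $k$.

On $M_k$ we have $g\le g_k\le e^{4T/(n-2)}g$. By Proposition 8(c), the dilatons change by at most $T$ in total. So the constant in Proposition 8 is uniform, and $\Lambda_k\le(1+Ch)^K\Lambda_0\le C$.

**The area estimate.** Using $M_k$ as a competitor in (5.1) gives
$$P_{g_{k+1}}(M_{k+1})\le\beta_k^pP_{g_k}(M_k)+h^2.$$
Thus $P_g(M_K)\le P_{g_K}(M_K)\le C$. By (2.4), the numbers $v_k=\operatorname{Vol}_g(M_k\setminus M_{k+1})$ satisfy
$$\sum_{k<K}v_k=\operatorname{Vol}_g(M\setminus M_K)\le C.$$

Since $\mathcal F(M_{k+1})\subset\mathcal F(M_k)$, Proposition 8(d) with $F=M_{k+1}$ gives
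$$A_{k+1}\ge A(M_k,g_{k+1})\ge\beta_k^pA_k-Ch^2-Ch\sqrt{v_k}.$$
Divide by $B_{k+1}^p\ge1$ and sum over $k$. By Cauchy–Schwarz, $\sum\sqrt{v_k}\le C\sqrt K$. Hence
$$B_K^{-p}A_K\ge A-CKh^2-Ch\sqrt K\ge A-C\sqrt h.\tag{5.2}$$

**Comparison with the uncharged inequality.** By Proposition 8(b) and $\Pi_K\le1$,
$$D_K\le(1+2h)^KD_0,\qquad B_K^2\ge(1+2h)^K\Pi_0.\tag{5.3}$$
Put $\kappa=\min_j(1-\lambda_j^2)>0$. Each $|\lambda_j^{(k)}|$ is nonincreasing in $k$, so every step has $\delta_j\ge\kappa h$. Consequently
$$|\lambda_j^{(K)}|\le\theta_K:=(1+\kappa h)^{-K}<1.$$
Apply Proposition 7(d) and Lemma 4(a) to the final data set:
$$D_K\ge(1-\theta_K)m_K\ge\tfrac12(1-\theta_K)a_K.$$
With (5.3), this yields
$$D_0\ge\tfrac12(1-\theta_K)\,\Pi_0\,B_K^{-2}a_K=\tfrac12(1-\theta_K)\,\Pi_0\Big(\frac{B_K^{-p}A_K}\omega\Big)^{2/p}.$$
Let $K\to\infty$ with $T$ fixed. By (5.2),
$$D_0\ge\tfrac12(1-e^{-\kappa T})\,\Pi_0\,a.$$
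Letting $T\to\infty$ proves (1.4). With Proposition 7(d) and (1.6), this proves Theorem 1(i),(ii) for trapped boundaries. ∎

## 6. Horizons and rigidity

Now consider an admissible data set bounded by a horizon, possibly singular.

### 6.1 Approximation

Take $M_\varepsilon$, $g_\varepsilon$ and $u_\varepsilon=1+\varepsilon v\ge1$ from (R4). On $M_\varepsilon$, keep the functions $f_j$ and replace $Y_j$ by $u_\varepsilon^{-2}Y_j$.

Since $u_\varepsilon$ is harmonic, (2.1) and (2.2) show that $S_g$, $|df_j|^2$, $|Y_j|^2$ and $\rho_j$ are multiplied by $u_\varepsilon^{-4/(n-2)}$ times $1$, $1$, $u_\varepsilon^{-4}$ and $u_\varepsilon^{-2}$, respectively. So these *$\varepsilon$-data* are admissible. Their charges are $q_j$, and their masses tend to $m$. Moreover,
$$A\le A(M_\varepsilon,g_\varepsilon)\le P_{g_\varepsilon}(M_\varepsilon),\qquad A\le P_g(M_\varepsilon)\le P_{g_\varepsilon}(M_\varepsilon),$$
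so all these areas tend to $A$. Applying Section 5 to the $\varepsilon$-data and letting $\varepsilon\to0$ proves Theorem 1(i) for horizons.

A subscript $\varepsilon$ will denote quantities of the $\varepsilon$-data.

**Lemma 9.** *Fix $j$ and $\lambda_j\in[-1,1]$, and suppose $I_{j,\varepsilon}\to0$. Then $|\lambda_j|<1$ and $\rho_j=0$ on $M$. Moreover, $Y_j=dw_j$ in $\Omega$ for a function $w_j$ that is continuous on $M$, vanishes on $\Sigma$, does not change sign, and tends to $\operatorname{artanh}\lambda_j$ at infinity.*

*Proof.* We drop the index $j$. Extend $\phi_\varepsilon$, $\chi_\varepsilon$ and $\xi_\varepsilon=\lambda\chi_\varepsilon$ by zero outside $M_\varepsilon$. Along a subsequence, $\phi_\varepsilon$ and $\xi_\varepsilon$ have weak-$*$ limits $\phi\ge0$ and $\xi$ in $L^\infty(\overline M)$. The function $\xi$ does not change sign.

By (3.5) and the uniform convergence $u_\varepsilon\to1$,
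$$\|d\phi_\varepsilon-\xi_\varepsilon Y\|_{L^2(M_\varepsilon)}+\|d\xi_\varepsilon-\phi_\varepsilon Y\|_{L^2(M_\varepsilon)}\to0.$$
The function $\xi_\varepsilon$ has no jump across $\partial M_\varepsilon$. The jump of $\phi_\varepsilon$ is at most $1$, and by Lemma 5 the area of $\partial M_\varepsilon$ in any compact subset of $\Omega$ tends to $0$. Hence, as distributions,
$$d\xi=\phi Y\ \text{ on }\overline M,\qquad d\phi=\xi Y\ \text{ in }\Omega.$$
Thus $\xi$ is locally Lipschitz on $\overline M$. It vanishes outside $M$, and therefore on $\Sigma$. In $\Omega$ both functions are smooth, and $\phi^2-\xi^2$ is constant.

Both functions have limits at infinity, because their gradients are $O(r^{-\tau-1})$. By Proposition 7(b), the $\chi_\varepsilon$ have bounded Dirichlet energy. The Sobolev inequality then bounds $1-\chi_\varepsilon$ in $L^{2n/(n-2)}$ on the end. Since $0\le1-\phi_\varepsilon\le1-\chi_\varepsilon$, both $1-\phi$ and $\lambda-\xi$ lie in that space. So $\phi\to1$ and $\xi\to\lambda$ at infinity, and
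$$\phi^2-\xi^2=1-\lambda^2.$$

If $|\lambda|=1$, then $|d\xi|\le|Y||\xi|$. Since $\xi=0$ on $\Sigma$, Gronwall's inequality gives $\xi\equiv0$, which contradicts $\xi\to\lambda$. Hence $|\lambda|<1$, and we can write
$$\phi=\sqrt{1-\lambda^2}\cosh w,\qquad\xi=\sqrt{1-\lambda^2}\sinh w.$$
Then $dw=Y$, and $w$ has the stated properties.

Finally, $|\xi_\varepsilon|\le|\lambda|\phi_\varepsilon$, so (3.5) gives $\int|\rho|\phi_\varepsilon^2\to0$. By weak lower semicontinuity, $\int_M|\rho|\phi^2=0$. Hence $\rho=0$. ∎

By part (i), $m\ge\sum s_j|q_j|$. Suppose equality holds, and choose $\lambda_j=\pm1$ with $\lambda_jq_j=|q_j|$. Then (3.3) gives $I_\varepsilon\le D_\varepsilon\to0$, which contradicts Lemma 9. This proves Theorem 1(ii) for horizons.

### 6.2 The equality case

Suppose equality holds in (1.5), and take $\lambda$ as in (1.6). Then
$$D=\mu=\tfrac12a\Pi.$$

**Step 1: $I_\varepsilon\to0$.** Apply one step of size $h$ to the $\varepsilon$-data. Inequality (1.4) holds for the resulting data, so Proposition 8(b) gives
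$$(1+2h)D_\varepsilon-2hI_\varepsilon\ge D_\varepsilon'\ge\tfrac12a_\varepsilon'\Pi'\ge\tfrac12(1+2h)\,\Pi\,\beta^{-2}a_\varepsilon'.\tag{6.1}$$
By Lemma 4(b), choose $F\subset M_\varepsilon$ as in Proposition 8(d). For fixed $h$ and small $\varepsilon$,
$$P_g(F)\le A_\varepsilon'+h^2\le(1+h)^pA_\varepsilon+h^2\le A+Ch.$$
By Lemma 5, $\operatorname{Vol}_g(M\setminus F)$ is then bounded by a quantity that depends only on $h$ and tends to $0$ with $h$. The numbers $\Lambda_\varepsilon$ are bounded. Proposition 8(d) therefore gives
$$\liminf_{\varepsilon\to0}\beta^{-p}A_\varepsilon'\ge A-o(h)\qquad(h\to0).$$
Insert this in (6.1) and use $D_\varepsilon\to\frac12a\Pi$. We obtain $2h\limsup_{\varepsilon\to0}I_\varepsilon\le o(h)$. Since $I_\varepsilon$ does not depend on $h$, it tends to $0$.

**Step 2: an uncharged metric.** Lemma 9 now applies for every $j$. Put
$$\phi_j=\sqrt{1-\lambda_j^2}\cosh w_j,\qquad\Phi=\prod_j\phi_j^{s_j},\qquad\tilde g=\Phi^{\frac4{n-2}}g.$$
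Since $dw_j=Y_j$ and $\rho_j=0$, each $\phi_j$ solves (3.1). So (3.4) gives $R_{\tilde g}\ge0$. Also
$$d\log\Phi=\sum_js_j\tanh(w_j)\,Y_j.$$
Hence $\tilde g$ is asymptotically flat, with mass $m-\sum s_j\lambda_jq_j=\mu$.

We have $\Phi^2\ge\Pi$ on $M$, while $\Phi^2=\Pi$ and $d\Phi=0$ on $\Sigma$. Therefore $M$ is still the unique perimeter minimizer, and the regular part of $\Sigma$ is still minimal. A positive Lipschitz conformal factor preserves almost-minimality. So $\Sigma$ is a horizon for $\tilde g$, with $\tilde a=\Pi a=2\mu$.

**Step 3: regularity of $\tilde g$.** Since $dw_j=Y_j$, the metric $\tilde g$ is smooth up to the regular part of $\Sigma$. To apply (R1) we also need a $C^{2,\alpha}$ extension across singular points. As $\cosh w$ is an entire function of $w^2$, it suffices to extend each $w_j^2$.

Drop the index, assume $w\ge0$ after a change of sign, and work in a coordinate ball. For $z,z'\in M$ in this ball, put
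$$e=z'-z,\qquad\mathcal R(z,z')=w(z')-w(z)-Y_z(e).$$
We claim that $|\mathcal R|\le C|e|^2$. If the segment $[z,z']$ lies in $\Omega$, this is Taylor's theorem.

Otherwise, by continuity we may assume $z,z'\in\Omega$. Let $z+\theta e$, $0<\theta\le1$, be the first point of the segment on $\Sigma$. Then $0=w(z)+\theta Y_z(e)+O(\theta^2|e|^2)$. Since $w\ge0$, this gives $w(z)+Y_z(e)\le C|e|^2$, and hence $\mathcal R(z,z')\ge-C|e|^2$. The same bound holds for $\mathcal R(z',z)$, and
$$\mathcal R(z,z')+\mathcal R(z',z)=(Y_{z'}-Y_z)(e)=O(|e|^2).$$
The claim follows.

Consider on $M$ the 2-jet
$$\big(w^2,\ \ 2wY,\ \ 2Y\otimes Y+2w\,\partial Y\big).$$
Its last component is Lipschitz. If $[z,z']\subset\Omega$, the Whitney conditions of class $C^{2,1}$ follow from Taylor's theorem. Otherwise $w(z)$ and $w(z')$ are $O(|e|)$, and the claim gives
$$w(z')^2=(w(z)+Y_z(e))^2+O(|e|^3),\qquad w(z')Y_{z'}=(w(z)+Y_z(e))\,Y_z+O(|e|^2).$$
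These are the required conditions, because the terms containing $w(z)\,\partial Y$ are absorbed in the errors. Whitney's extension theorem [20, Chapter VI, Theorem 4] and a partition of unity give a $C^{2,1}$ extension of $w^2$.

**Step 4: identification.** By the equality case of (R1), $(M,\tilde g)$ is the Schwarzschild exterior of mass $\mu$:
$$\tilde g=t^{-2}dr^2+r^2g_{S^{n-1}},\qquad t=\sqrt{1-2\mu r^{2-n}}.$$
In particular $R_{\tilde g}=0$. By (3.4), each function $f_j+\log\phi_j-\log\Phi$ is constant. It vanishes at infinity, so $e^{f_j}\phi_j=\Phi$. Consequently
$$\operatorname{div}\big(\Phi^2\,d\tanh w_j\big)=(1-\lambda_j^2)\operatorname{div}(e^{2f_j}Y_j).\tag{6.2}$$
The right side is zero, so $\tanh w_j$ is $\tilde g$-harmonic by (2.1). It vanishes on $\Sigma$ and tends to $\lambda_j$, so it equals $\lambda_jt$. Therefore
$$\phi_j^{-2}=\frac{1-\lambda_j^2t^2}{1-\lambda_j^2}=Z_j,\qquad\Phi^{-2}=Z,\qquad e^{2f_j}=\frac{Z_j}Z,\qquad Y_j=d\operatorname{artanh}(\lambda_jt).$$
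This is the model (1.3).

**The converse.** For the model, put $w_j=\operatorname{artanh}(\lambda_jt)$, $\phi_j=Z_j^{-1/2}$ and $\Phi=Z^{-1/2}$. Since $t$ is harmonic for the Schwarzschild metric, (6.2) gives $\rho_j=0$. Then $\phi_j$ solves (3.1), and (3.4) shows that (1.2) holds with equality.

The charges are $2\mu\lambda_j/(1-\lambda_j^2)=q_j$, and the mass is $\mu+\sum s_j\lambda_jq_j=\sum s_j\sqrt{\mu^2+q_j^2}$. The coordinate spheres $S_r$ satisfy
$$\big(|S_r|/\omega\big)^{2/p}=\prod_j\Big(r^{n-2}+\sqrt{\mu^2+q_j^2}-\mu\Big)^{s_j}.$$
The sphere $r^{n-2}=2\mu$ is minimal, and all larger ones have positive mean curvature. So the boundary is a horizon, by the argument for (2.5), and equality holds in (1.5). This completes the proof of Theorem 1. ∎
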